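\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rep}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Plurisubharmonicity of twisted $L^2$-torsion and\\
the convexity of $L^2$-Alexander torsions}
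\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the logarithm of the twisted $L^2$-torsion of a compact orientable
$3$-manifold with empty or toroidal boundary is plurisubharmonic on the
$\mathrm{GL}_d(\C)$-representation variety, for every regular covering whose deck
group is not virtually cyclic. Nothing else is assumed about the deck group, and
this condition cannot be dropped. The same holds for finite $2$-complexes of Euler
characteristic zero. As a consequence we settle the convexity problem raised by
Dubois, Friedl and L\"uck \cite{DFL}. For these coverings the $L^2$-Alexander
torsion is multiplicatively convex, without the correction factor in Liu's theorem
\cite{Liu}, while convexity in the ordinary sense can fail. The proof constructs
approximate holomorphic inverses of the boundary operator by comparing the growth
of the deck group with orders of vanishing.
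\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The $L^2$-Alexander invariant of a knot was introduced by Li and Zhang \cite{LZ}.
Dubois, Friedl and L\"uck \cite{DFL} extended it to triples consisting of a
$3$-manifold $N$, a homomorphism $\gamma:\pi_1(N)\to G$, and a class
$\phi\in H^1(N;\R)$ that factors through $\gamma$. The result is a function
$\tau^{(2)}(N,\phi,\gamma)(t)$ of $t>0$, defined up to a factor $t^r$. Suppose that
$\gamma$ is the identity and $N$ is aspherical with empty or incompressible
toroidal boundary. Then the value at $t=1$ is $e^{\Vol(N)/6\pi}$, by L\"uck and
Schick \cite{LS}, and the degree is the Thurston norm of $\phi$, by Friedl and
L\"uck \cite{FL} and by Liu \cite{Liu}. More generally, $L^2$-torsion can be
twisted by any finite-dimensional representation \cite{Lu2}. The resulting function
on the representation variety is real analytic near the holonomy of a hyperbolic
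structure, by B\'enard and Raimbault \cite{BR}, and it is positive, by Duan
\cite{Du1}.

Less is known about the shape of these functions. After computing the torsion of a
fibered class for small and large $t$, Dubois, Friedl and L\"uck suggested that it
is continuous and convex \cite[\S1.3]{DFL}. Ordinary convexity depends on the choice
of the factor $t^r$. The invariant notion is \emph{multiplicative convexity}, that
is, convexity of $s\mapsto\log\tau^{(2)}(e^s)$. For residually finite $G$ and an
$L^2$-acyclic covering, Liu \cite[Theorems 1.2 and 1.4]{Liu} proved continuity and
showed that
\begin{equation}\label{liu}
\tau^{(2)}(N,\phi,\gamma)(t)\cdot\max\{1,t\}^m
\end{equation}
is multiplicatively convex when $m$ is sufficiently large. Duan
\cite[Theorem 5.7]{Du1} proved a several-variable version of the underlying
statement about determinants. The extra factor in \eqref{liu} arises because the
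torsion is a quotient of determinants.

We show that one can take $m=0$ whenever the image of $\gamma$ is not virtually
cyclic, and we decide the remaining case as well. This follows from a stronger
statement: the logarithm of the torsion is plurisubharmonic on the whole
representation variety. The proof uses no virtual fibering, residual finiteness or
soficity, and no case of the Atiyah or determinant conjecture.

\begin{rem}
The classical model is the following. The abelian Reidemeister torsion of a
$3$-manifold can have a pole when $b_1=1$, but is a Laurent polynomial when
$b_1\ge2$ (see \cite{Tu}). Our theorem is an $L^2$-counterpart of this absence of
poles. Related convexity results for degrees and Newton polytopes over skew fields
are due to Friedl and Harvey \cite{FH} and to Kielak \cite{Ki}.
\end{rem}

\subsection{The main theorems}

Throughout the paper, $X$ is one of the following:
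\begin{itemize}
\item[(I)] a finite connected CW complex of dimension at most $2$ with $\chi(X)=0$;
\item[(II)] a closed connected orientable $3$-manifold.
\end{itemize}
A compact connected orientable $3$-manifold with nonempty toroidal boundary
collapses to a complex of type (I), so it is covered too.

Let $\pi=\pi_1(X)$, let $\gamma:\pi\to G$ be an epimorphism, and let $\lambda$ be
the left regular representation of $G$. A point $\rho$ of
$\Rep_d=\Hom(\pi,\mathrm{GL}_d(\C))$ defines an action
\[
\theta_\rho(g)=\lambda(\gamma(g))\otimes\rho(g)
\quad\text{of $\pi$ on }H=\ell^2(G)\otimes\C^d .
\]
Let $\tau^{(2)}(X,\gamma;\rho)\in[0,\infty)$ be the $L^2$-torsion of $X$ with these
coefficients (see \S\ref{sec:torsion}), and put
\[
u(\rho)=\log\tau^{(2)}(X,\gamma;\rho)\in[-\infty,\infty).
\]

\begin{thm}\label{main}
If $G$ is not virtually cyclic, then $u$ is plurisubharmonic on $\Rep_d$ for every
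$d\ge1$.
\end{thm}

Thus, on the regular part of any irreducible component where
$u\not\equiv-\infty$, the current $dd^cu$ is closed and positive. It plays the role
of the zero divisor of an Alexander polynomial.

For $\xi\in H^1(G;\R)$ put $U(\xi)=u(e^{\xi\circ\gamma})$. If
$\phi=\xi\circ\gamma$, the $L^2$-Alexander torsion is represented by
$\tau^{(2)}(X,\phi,\gamma)(e^s)=e^{U(s\xi)}$.

\begin{thm}\label{convex}
Suppose that $G$ is not virtually cyclic.
\begin{enumerate}
\item For every $\rho\in\Rep_d$, the function
$\xi\mapsto u(e^{\xi\circ\gamma}\rho)$ on $H^1(G;\R)$ is either identically
$-\infty$, or finite and convex. In particular $\tau^{(2)}(X,\phi,\gamma)$ is either
identically zero, or positive, continuous and multiplicatively convex.
\item If $U(0)>-\infty$, then the degree
\[
\deg(\xi)=\lim_{s\to+\infty}\frac{U(s\xi)+U(-s\xi)}{s}
\]
exists and is a seminorm on $H^1(G;\R)$.
\end{enumerate}
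\end{thm}

For sofic $G$, the condition $U(0)>-\infty$ just means that the $L^2$-Betti numbers
of the covering vanish \cite{ES}.

Now let $N$ be a compact orientable irreducible $3$-manifold with infinite
fundamental group and with empty or incompressible toroidal boundary, and let
$\gamma$ be the identity. By Poincar\'e duality, $U(\phi)-U(-\phi)$ is linear in
$\phi$ \cite{DFL2,FL}. We subtract a linear function so that $U$ is even. Let $x_N$
be the Thurston norm, and let
\[
\mathcal B^*=\{e\in H_1(N;\R):\ \phi(e)\le x_N(\phi)\text{ for all }\phi\}
\]
be its dual unit ball, a compact polytope. Write $\Vol(N)$ for the total volume of
the hyperbolic pieces of $N$, and $C(N,\phi)$ for the leading coefficient of the
$L^2$-Alexander torsion, recalled in \eqref{known}.

\begin{cor}\label{legendre}
There is a unique continuous concave function $h_N$ on $\mathcal B^*$ such that
\[
U(\phi)=\max_{e\in\mathcal B^*}\Big(h_N(e)+\tfrac12\phi(e)\Big)
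\quad\text{for all }\phi\in H^1(N;\R).
\]
It satisfies $0\le h_N\le h_N(0)=\Vol(N)/6\pi$. Its maximum on the face
$\{e:\phi(e)=x_N(\phi)\}$ is $\log C(N,\phi)$.
\end{cor}

This is modelled on the Legendre transform of the Ronkin function of a polynomial
\cite{KOS}. The last assertion recovers Duan's theorem \cite{Du2} that $C(N,\phi)$
is constant on open Thurston cones.

\begin{rem}
Two complements complete the answer to the convexity problem.
Proposition~\ref{cyclic} decides multiplicative convexity when $G$ is virtually
cyclic. Proposition~\ref{ordinary} treats the representative $\tau$ used for fibered
classes in \cite{DFL}: the function $t\,\tau(t)$ is always convex in the ordinary
sense, but $\tau(t)$ need not be.
\end{rem}

\subsection{Main ideas}

Consider a complex of type (I) and a holomorphic disc $z\mapsto\rho_z$ in $\Rep_d$.
For any holomorphic family of operators $R(z):C_0\to C_1$ one has
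\[
u+\log\det(\p_1R)=\log\det(\p_2,\,R),
\]
where $\det$ is the regular Fuglede--Kadison determinant. The right-hand side is
subharmonic. If $\p_1$ had a bounded holomorphic right inverse, the theorem would
follow. But $\p_1$ need not be surjective. For instance, it is not surjective when
$G$ is amenable and $\rho$ is trivial. The usual choice of $R$ gives
$\p_1R=\theta_\rho(g)-1$, and this produces the extra factor in \eqref{liu}.

\subsubsection{Choosing the denominator}

The sub-mean value inequality needs much less than an inverse. It is enough that
$\log\det(\p_1R)$ is at most $\ep$ on the disc and at least $-\ep$ at its centre.
We are free to choose a new $R$ for each disc and each $\ep$, and its norm may be
very large.

\subsubsection{Growth versus order of vanishing}

Modulo the image of $\p_1$, the operator $\lambda(\gamma(g))\otimes1$ agrees with
$1\otimes\rho_z(g)^{-1}$. So each linear relation among the functions
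$z\mapsto\rho_z(g)^{-1}$ gives an operator that factors through $\p_1$ and does not
depend on $z$.

For words of length at most $n$, these functions have size $e^{O(n)}$. By the
Schwarz lemma, $O(n)$ linear conditions suffice to make a combination of them
exponentially small. This is the familiar auxiliary function argument of Siegel. On
the other hand, a ball of radius $n$ in $G$ has at least $n^2/2$ elements. Hence
almost all directions in the space of coefficients are approximate relations.
Averaging over them gives an approximate right inverse away from a submodule of
dimension $O(1/n)$. The contribution of that submodule is controlled by a bound on
the small spectrum of $\p_1\p_1^*$, which comes from the same construction.

\subsection{Organization}

In \S\ref{sec:prelim} we recall determinants and torsion. In \S\ref{sec:key} we
state three intermediate results and deduce Theorem~\ref{main}. The first is proved
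in \S\ref{sec:border}, and the other two in \S\ref{sec:inverse}. In
\S\ref{sec:convex} we prove Theorem~\ref{convex} and Corollary~\ref{legendre}.
Finally, \S\ref{sec:sharp} treats virtually cyclic groups and ordinary convexity.

\section{Preliminary}\label{sec:prelim}

\subsection{Conventions}

Finite groups count as virtually cyclic. Subharmonic functions may be identically
$-\infty$. A function on $\Rep_d$ is plurisubharmonic if it is upper semicontinuous
and its pullback to every holomorphic disc is subharmonic.

We use one fact about groups, due to Justin \cite{Ju}; see also \cite{WD}. If $G$
is finitely generated and not virtually cyclic, then for any finite generating set
it has at least $n+1$ elements of word length exactly $n$. So the number $b_n$ of
elements of length at most $n$ satisfies
\begin{equation}\label{growth}
b_n\ge n^2/2 .
\end{equation}

\subsection{A brief review of Fuglede--Kadison determinants}

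Modules are finitely generated Hilbert modules over the von Neumann algebra of $G$,
and operators are bounded module maps. We write $\Tr$ and $\dim$ for the von Neumann
trace and dimension, so that $\dim H=d$. We put $\|A\|_1=\Tr|A|$. For $A:V\to W$ let
\[
\ld A=\tfrac12\Tr\log(A^*A)\in[-\infty,\infty).
\]
If $A$ is injective, this is the logarithm of the Fuglede--Kadison determinant
$\det A$. Otherwise it is $-\infty$. We call $A$ \emph{square} if $\dim V=\dim W$. A
square operator is injective if and only if it has dense image.

\begin{lem}\label{det}\leavevmode
\begin{enumerate}
\item For square operators, $\ld(AB)=\ld A+\ld B$ and $\ld A^*=\ld A$. For a block
triangular operator with square diagonal blocks, $\ld$ is the sum of its values on
those blocks.
\item The function $\ld$ is upper semicontinuous in norm, and $\ld A(z)$ is
subharmonic if $A(z)$ is holomorphic.
\item For an endomorphism $A$ we have $\ld A\le\|A-1\|_1$.
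\item If $S\ge0$, $\ld S>-\infty$, and $q$ is an orthogonal projection, then
$\ld(qSq|_{\im q})\ge\Tr(q\log S)$.
\end{enumerate}
\end{lem}

\begin{proof}
If the factors, or the diagonal blocks, are injective, then (1) is
\cite[Theorem 3.14]{Lu1}. Otherwise both sides are $-\infty$, by a dimension count.

Part (2) is due to Brown \cite{Br}. We recall the argument. The function $2\ld A$ is
the decreasing limit, as $\delta\downarrow0$, of the continuous functions
$\Tr\log(\delta+A^*A)$. For a holomorphic family with derivative $A'$,
\[
\p_z\p_{\bar z}\Tr\log(\delta+A^*A)
=\delta\Tr\big((\delta+A^*A)^{-1}(A')^*(\delta+AA^*)^{-1}A'\big)\ge0 .
\]

For (3), the inequality $\log x\le x-1$ gives
$\ld A\le\|A\|_1-\|1\|_1\le\|A-1\|_1$.

For (4), the logarithm is operator concave, so Davis' inequality \cite{Da} gives
$q\log(S+\delta)q\le\log(q(S+\delta)q)$ on $\im q$. Take traces and let
$\delta\downarrow0$.
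\end{proof}

\subsection{Twisted \texorpdfstring{$L^2$}{L2}-torsion}\label{sec:torsion}

In case (I) we collapse a maximal tree, so that $X$ has one vertex. In case (II) we
use the cell structure of a Heegaard splitting, with one vertex and one $3$-cell.
Regard the cellular chains of the universal cover as right $\Z\pi$-modules, and
tensor them with $H$ through $\theta_\rho$. We obtain a complex
\begin{equation}\label{complex}
0\to C_3\xrightarrow{\p_3}C_2\xrightarrow{\p_2}C_1\xrightarrow{\p_1}C_0\to0
\end{equation}
whose modules do not depend on $\rho$ and whose differentials are holomorphic in
$\rho$. In case (I), $C_3=0$. Since $\chi(X)=0$,
\begin{equation}\label{euler}
\dim C_2-\dim C_3=\dim C_1-\dim C_0 .
\end{equation}
For suitable oriented lifts of the cells, $\p_1$ is the row
\begin{equation}\label{row}
B_\rho=\big(\theta_\rho(x_1)-1,\ \dots,\ \theta_\rho(x_k)-1\big):H^k\to H,
\end{equation}
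where $x_1,\dots,x_k$ generate $\pi$. In case (II), $\p_3$ is the column with
entries $\theta_\rho(y_i)-1$, where the $y_i$ are the generators given by the dual
$1$-skeleton. Put $\rho^\dagger(g)=\rho(g^{-1})^*$. Then
\begin{equation}\label{dual}
\p_3(\rho)^*=\big(\theta_{\rho^\dagger}(y_1^{-1})-1,\ \dots,\
\theta_{\rho^\dagger}(y_k^{-1})-1\big)
\end{equation}
is again of the form \eqref{row}.

Following \cite{DFL,Liu}, we set
\[
\tau^{(2)}(X,\gamma;\rho)=\frac{\det\p_2}{\det\p_1\cdot\det\p_3}
\]
if \eqref{complex} is weakly acyclic and these determinants are positive. Each
determinant is taken on the orthogonal complement of the kernel. In all other cases
we set $\tau^{(2)}(X,\gamma;\rho)=0$.

By the usual simple homotopy invariance, other cell structures and lifts change $u$
by $\log|\det\rho(g)|$ for some $g\in\pi$, which is pluriharmonic. Using left
modules replaces $\rho$ by its dual and $\phi$ by $-\phi$. Neither change affects
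our statements. Assuming that $\gamma$ is onto is no restriction, because
determinants are invariant under induction.

\section{Three Key Intermediate Results}\label{sec:key}

The first result expresses the torsion as a quotient with a denominator of our
choice.

\begin{thm}[Bordered determinant formula]\label{border}
Suppose that $\ld\p_1^*$ and $\ld\p_3$ are finite. For $R:C_0\to C_1$ and
$Q:C_2\to C_3$, put
\[
D(R,Q)=\begin{pmatrix}\p_2&R\\ Q&0\end{pmatrix}:C_2\oplus C_0\to C_1\oplus C_3 .
\]
Then, in $[-\infty,\infty)$,
\[
\ld D(R,Q)=u(\rho)+\ld(\p_1R)+\ld(Q\p_3).
\]
\end{thm}

In the next two theorems $G$ is not virtually cyclic, and $B_\rho$ is the operator
\eqref{row} for an arbitrary finite generating set of $\pi$.

\begin{thm}[Small spectrum]\label{small}
For every compact set $\mathcal K\subset\Rep_d$ there is a constant $C$ such that
\[
\Tr\one_{[0,e^{-y}]}(B_\rho B_\rho^*)\le\frac{C}{y^2}
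\qquad(\rho\in\mathcal K,\ y\ge1).
\]
The function $\rho\mapsto\ld B_\rho^*$ is finite and continuous on $\Rep_d$.
\end{thm}

\begin{thm}[Almost constant denominators]\label{inverse}
Let $z\mapsto\rho_z\in\Rep_d$ be holomorphic near the closed unit disc, and write
$B(z)=B_{\rho_z}$. For every $\ep>0$ there is a family $R(z):H\to H^k$, holomorphic
near the closed unit disc, such that
\[
\ld\big(B(z)R(z)\big)\le\ep\quad\text{for }|z|\le1,
\qquad
\ld\big(B(0)R(0)\big)\ge-\ep .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
We treat case (II). In case (I), omit the terms involving $\p_3$.

By Theorem~\ref{small} and \eqref{dual}, the functions $\ld\p_1^*$ and $\ld\p_3$ are
finite and continuous. So Theorem~\ref{border} applies at every $\rho$. Taking
$R=\p_1^*$ and $Q=\p_3^*$ gives
\[
u=\ld D(\p_1^*,\p_3^*)-2\ld\p_1^*-2\ld\p_3 .
\]
By Lemma~\ref{det}(2), $u$ is upper semicontinuous.

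Let $\rho_z$ be holomorphic near the closed unit disc, and let $\ep>0$. Apply
Theorem~\ref{inverse} to $\p_1$ to obtain $R(z)$. The family
$z\mapsto(\rho_{\bar z})^\dagger$ is holomorphic too. Apply the theorem to it, with
the generators $y_i^{-1}$, to obtain $\widetilde R(z)$. Then
$Q(z)=\widetilde R(\bar z)^*$ is holomorphic. By \eqref{dual} and
Lemma~\ref{det}(1), $\ld(Q\p_3)$ is also at most $\ep$ on the disc and at least
$-\ep$ at $0$.

The function $v(z)=\ld D(R(z),Q(z))$ is subharmonic by Lemma~\ref{det}(2).
Theorem~\ref{border} now gives
\[
u(\rho_0)-2\ep\le v(0)\le\frac1{2\pi}\int_0^{2\pi}v(e^{i\vartheta})\,d\vartheta
\le\frac1{2\pi}\int_0^{2\pi}u(\rho_{e^{i\vartheta}})\,d\vartheta+2\ep .
\]
Let $\ep\to0$. Since the disc was arbitrary, $u$ is plurisubharmonic.
\end{proof}

\section{The Bordered Determinant Formula}\label{sec:border}

\begin{proof}[Proof of Theorem~\ref{border}]
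Put $V=\overline{\im\p_3}\subset C_2$ and $Z=\ker\p_1\subset C_1$. By hypothesis,
$\p_3$ is injective and $\p_1$ has dense image. Together with \eqref{euler}, this
shows that the restrictions
\[
\p_3':C_3\to V,\qquad\p_2':V^\perp\to Z,\qquad\p_1':Z^\perp\to C_0
\]
are square. The numbers $\ld\p_3'=\log\det\p_3$ and $\ld\p_1'=\log\det\p_1$ are
finite. The complex is weakly acyclic exactly when $\p_2'$ is injective. Hence
\begin{equation}\label{udef}
u(\rho)=\ld\p_2'-\ld\p_1'-\ld\p_3' ,
\end{equation}
including the cases in which the torsion is defined to be zero.

Order the source of $D(R,Q)$ as $V\oplus V^\perp\oplus C_0$ and its target as
$C_3\oplus Z\oplus Z^\perp$. Since $\p_2$ vanishes on $V$ and takes values in $Z$,
\[
D(R,Q)=\begin{pmatrix}Q|_V&*&0\\0&\p_2'&*\\0&0&\Pi R\end{pmatrix},
\]
where $\Pi$ is the orthogonal projection onto $Z^\perp$. The diagonal blocks are
square. Moreover $Q\p_3=Q|_V\,\p_3'$ and $\p_1R=\p_1'\,\Pi R$. By
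Lemma~\ref{det}(1),
\[
\ld D(R,Q)=\big(\ld(Q\p_3)-\ld\p_3'\big)+\ld\p_2'+\big(\ld(\p_1R)-\ld\p_1'\big).
\]
The theorem follows from \eqref{udef}.
\end{proof}

\section{Approximate Right Inverses}\label{sec:inverse}

In \S\ref{sec:average} we attach an approximate right inverse of $B_\rho$ to a space
of coefficients. We then make two choices of that space, to prove
Theorems~\ref{small} and~\ref{inverse}.

\subsection{Averaging over a space of coefficients}\label{sec:average}

Fix $n\ge1$. Choose a set $W\subset\pi$ of words of length at most $n$ in the
$x_i^{\pm1}$, which $\gamma$ maps bijectively onto the ball of radius $n$ in $G$. By
\eqref{growth},
\[
n^2/2\le b_n=|W|\le(2k+1)^n .
\]
Let $M\ge1$ be an upper bound for the norms $\|\rho(x_i^{\pm1})\|$.

For a word $g=s_1\cdots s_l\in W$ we have the identities
\[
g-1=\sum_{j=1}^l(s_j-1)s_{j+1}\cdots s_l,\qquad x_i^{-1}-1=-(x_i-1)x_i^{-1}
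\]
in $\Z\pi$. They give an operator $R_g(\rho):H\to H^k$, holomorphic in $\rho$, with
\begin{equation}\label{fox}
B_\rho R_g(\rho)=\theta_\rho(g)-1,\qquad\|R_g(\rho)\|\le nM^n .
\end{equation}

Let $E\subset\C^W$ be a linear subspace with orthonormal basis $c^1,\dots,c^m$. Put
$v_j=\sum_{g\in W}c^j_g\,\lambda(\gamma(g))$, and define
\begin{align*}
a&=\frac1{b_n}\sum_{j=1}^m v_jv_j^*\otimes1,\\
e(\rho)&=\frac1{b_n}\sum_{j=1}^m v_j^*\otimes\sum_{g\in W}c_g^j\,\rho(g)^{-1},\\
P(\rho)&=\frac1{b_n}\sum_{j=1}^m\sum_{g\in W}c^j_g\,R_g(\rho)
\big(v_j^*\otimes\rho(g)^{-1}\big).
\end{align*}
For fixed $E$, the operator $a$ is constant, while $e$ and $P$ are holomorphic in
$\rho$. Let $q=\one_{[0,1/2)}(a)$.

\begin{lem}\label{average}
We have $0\le a\le1$ and
\begin{gather}
B_\rho P(\rho)=a-e(\rho),\label{identity}\\
\Tr q\le\frac{4d\,\codim E}{n^2},\label{traceq}\\
\|P(\rho)\|\le n\,b_nM^{2n},\qquad\|e(\rho)\|\le b_nM^n.\label{norms}
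\end{gather}
\end{lem}

\begin{proof}
We have
\[
(\theta_\rho(g)-1)\big(v_j^*\otimes\rho(g)^{-1}\big)
=\lambda(\gamma(g))v_j^*\otimes1-v_j^*\otimes\rho(g)^{-1}.
\]
Multiply by $c_g^j/b_n$, sum, and use \eqref{fox}. This proves \eqref{identity}.

Complete $c^1,\dots,c^m$ to an orthonormal basis $c^1,\dots,c^{b_n}$ of $\C^W$, and
define $v_j$ for all $j$ as above. Since
$\sum_jc^j_g\overline{c^j_h}=\delta_{gh}$, we have
$\sum_{j=1}^{b_n}v_jv_j^*=b_n$. Hence
\[
1-a=\frac1{b_n}\sum_{j>m}v_jv_j^*\otimes1\ge0 .
\]
As $\gamma$ is injective on $W$, each operator $v_jv_j^*$ on $\ell^2(G)$ has trace
$\sum_g|c^j_g|^2=1$. Thus $\Tr(1-a)=d\,\codim E/b_n$. Now \eqref{traceq} follows
from $q\le2(1-a)$.

Finally, $\|v_j\|\le\sum_g|c^j_g|\le b_n^{1/2}$ and $m\le b_n$. These bounds and
\eqref{fox} give \eqref{norms}.
\end{proof}

\subsection{Proof of Theorem \ref{small}}

Choose $M$ uniformly for $\rho\in\mathcal K$, and choose $A\ge1$ so that
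$n\,b_nM^{2n}\le e^{An}$ for all $n\ge1$. Fix $\rho\in\mathcal K$, put
$S=B_\rho B_\rho^*$, and take the space of exact relations
\[
E=\Big\{c\in\C^W:\ \sum_gc_g\,\rho(g)^{-1}=0\Big\}.
\]
Then $\codim E\le d^2$ and $e(\rho)=0$. By \eqref{identity},
$a=a^*=P(\rho)^*B_\rho^*$.

Let $y\ge4An$, and let $f\ne0$ lie in the image of $\one_{[0,e^{-y}]}(S)$. Then
\[
\|af\|\le e^{An}\|B_\rho^*f\|\le e^{An-y/2}\|f\|<\tfrac12\|f\|.
\]
So $f\notin\ker q$. Thus $q$ is injective on this spectral subspace, and
\eqref{traceq} gives
\[
\Tr\one_{[0,e^{-y}]}(S)\le\Tr q\le 4d^3/n^2 .
\]
For $y\ge4A$, take $n=\lfloor y/4A\rfloor\ge y/8A$. For $1\le y\le4A$, use the
trivial bound $d$. This proves the first assertion. In particular, $S$ is injective.

It follows that for every $K\ge1$,
\begin{equation}\label{tail}
0\le\Tr\big(\log\max(S,e^{-K})-\log S\big)
=\int_K^\infty\Tr\one_{[0,e^{-y}]}(S)\,dy\le\frac CK .
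\end{equation}
The function $\rho\mapsto\Tr\log\max(S,e^{-K})$ is continuous. By \eqref{tail}, it
converges uniformly on $\mathcal K$ to $\Tr\log S=2\ld B_\rho^*$ as $K\to\infty$.
This proves the second assertion. \qed

\subsection{Proof of Theorem \ref{inverse}}

Choose $r>1$ so that $\rho_z$ is holomorphic near $\{|z|\le r\}$, and choose $M$
uniformly on this disc. Fix an integer $\kappa\ge1$ with $r^\kappa\ge2(2k+1)M$. This
time we take the space of approximate relations
\[
E=\Big\{c\in\C^W:\ \sum_gc_g\,\rho_z(g)^{-1}=O(z^{\kappa n})\text{ as }z\to0\Big\}.
\]
It has codimension at most $d^2\kappa n$. By \eqref{traceq},
\begin{equation}\label{qsmall}
\Tr q\le4d^3\kappa/n .
\end{equation}
The function $e(z)=e(\rho_z)$ vanishes to order at least $\kappa n$ at $0$. By
\eqref{norms} and the Schwarz lemma,
\begin{equation}\label{esmall}
e(0)=0,\qquad\|e(z)\|\le b_nM^nr^{-\kappa n}\le2^{-n}\quad\text{for }|z|\le1 .
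\end{equation}

Let $a'$ be the inverse of $a$ on $\ker q$, extended by zero on $\im q$. Thus
$aa'=1-q$ and $\|a'\|\le2$. Define the holomorphic family
\[
R(z)=P(\rho_z)\,a'+B(0)^*q .
\]
By \eqref{identity},
\begin{equation}\label{BR}
B(z)R(z)=1-q-e(z)a'+B(z)B(0)^*q .
\end{equation}

\noindent$\bullet$ \emph{The upper bound on the disc.}
Let $\beta=\max_{|z|\le1}\|B(z)\|$. Lemma~\ref{det}(3) and
\eqref{qsmall}--\eqref{BR} give
\begin{equation}\label{upper}
\ld\big(B(z)R(z)\big)\le2^{1-n}d+(1+\beta^2)\frac{4d^3\kappa}{n}
\quad\text{for }|z|\le1 .
\end{equation}

\noindent$\bullet$ \emph{The lower bound at the centre.}
Put $S=B(0)B(0)^*$. Since $e(0)=0$, we have $B(0)R(0)=1-q+Sq$. This operator is
triangular with respect to $H=\ker q\oplus\im q$, with diagonal blocks $1$ and
$qSq$. By Lemma~\ref{det}(1), Lemma~\ref{det}(4) and \eqref{tail},
\[
\ld\big(B(0)R(0)\big)\ge\Tr(q\log S)\ge-K\Tr q-\frac CK
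\quad\text{for every }K\ge1 .
\]
Taking $K=\sqrt n$, we obtain
\begin{equation}\label{lower}
\ld\big(B(0)R(0)\big)\ge-\frac{4d^3\kappa+C}{\sqrt n}.
\end{equation}

The constants $\beta$, $\kappa$ and $C$ do not depend on $n$. So \eqref{upper} and
\eqref{lower} prove the theorem once $n$ is large. \qed

\section{Convexity on Cohomology}\label{sec:convex}

\begin{proof}[Proof of Theorem~\ref{convex}]
(1) By Theorem~\ref{main}, the function $F(\zeta)=u(e^{\zeta\circ\gamma}\rho)$ is
plurisubharmonic on $H^1(G;\C)$. Let $\eta\in H^1(G;\R)$. Multiplication by the
function $e^{i\eta}$ is a unitary operator on $\ell^2(G)$, and it conjugates
$\lambda(g)$ to $e^{i\eta(g)}\lambda(g)$. It fixes the trace vector, so this
conjugation preserves dimensions and determinants. Hence $F(\zeta+i\eta)=F(\zeta)$.

For real classes $\xi_0$ and $\xi_1$, the function
$z\mapsto F(\xi_0+z(\xi_1-\xi_0))$ is therefore subharmonic on $\C$ and depends only
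on $\operatorname{Re}z$. Such a function is either identically $-\infty$, or a
finite convex function of $\operatorname{Re}z$. This proves (1).

(2) We may assume that $H^1(G;\R)\ne0$. Choose $g\in\pi$ such that $\gamma(g)$ has
infinite order. The elements $x_i-1$ generate the augmentation ideal of $\Z\pi$ as a
right ideal, and in case (II) the $y_i-1$ generate it as a left ideal. So there are
operators $R$ and $Q$, given by fixed matrices over $\Z\pi$, with
$\p_1R=\theta_\rho(g)-1$ and, in case (II), $Q\p_3=\theta_\rho(g)-1$. For
$\rho=e^{\xi\circ\gamma}$, Jensen's formula gives
\[
\ld(\theta_\rho(g)-1)=\max\{0,\xi(\gamma(g))\}\ge0 .
\]
The norm of $D(R,Q)$ grows at most exponentially in $|\xi|$. By
Theorem~\ref{border},
\[
U(\xi)\le\ld D(R,Q)\le C(1+|\xi|).
\]
Since $U$ is finite and convex, the limit
$U_\infty(\xi)=\lim_{s\to+\infty}U(s\xi)/s$ exists. It is finite, convex and
positively homogeneous. Hence $\deg(\xi)=U_\infty(\xi)+U_\infty(-\xi)$ is a
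seminorm.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{legendre}]
The manifold $N$ is aspherical, and it is closed or its fundamental group contains
$\Z^2$. So $\pi_1(N)$ is not virtually cyclic. For the even normalization, the
theorems of L\"uck--Schick \cite{LS} and Liu \cite[Theorem 1.2]{Liu} say that
\begin{equation}\label{known}
U(0)=\frac{\Vol(N)}{6\pi},\qquad
\lim_{s\to+\infty}\Big(U(s\phi)-\frac s2\,x_N(\phi)\Big)=\log C(N,\phi)\in[0,\infty).
\end{equation}
By Theorem~\ref{convex}, $U$ is convex. A convex function of $s$ with a finite limit
at $+\infty$ is nonincreasing. Therefore
\begin{equation}\label{pinch}
\tfrac12x_N\le U\le\tfrac12x_N+U(0).
\end{equation}

Put $h_N(e)=\inf_\phi\big(U(\phi)-\frac12\phi(e)\big)$. This function is concave and
upper semicontinuous. By \eqref{pinch}, it lies between $0$ and $U(0)$ on
$\mathcal B^*$, and it is $-\infty$ elsewhere. It is continuous on $\mathcal B^*$
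because $\mathcal B^*$ is a polytope \cite[Theorem 10.2]{Ro}. As $U$ is even and
convex, $h_N(0)=\min U=U(0)$. The formula for $U$ and the uniqueness of $h_N$ follow
from Legendre duality \cite[Theorem 12.2]{Ro}. Finally,
\[
U(s\phi)-\frac s2x_N(\phi)
=\max_{e\in\mathcal B^*}\Big(h_N(e)-\frac s2\big(x_N(\phi)-\phi(e)\big)\Big).
\]
By compactness, the right-hand side tends to the maximum of $h_N$ on the face
$\{\phi(e)=x_N(\phi)\}$ as $s\to+\infty$.
\end{proof}

\section{Virtually Cyclic Groups and Ordinary Convexity}\label{sec:sharp}

\subsection{Virtually cyclic deck groups}

This case reduces to the classical Alexander polynomial. Let $N$ be a compact
connected orientable $3$-manifold with empty or toroidal boundary. Suppose that $G$
is virtually cyclic and $\phi=\xi\circ\gamma\ne0$. After rescaling, $\xi$ maps $G$
onto $\Z$, with finite kernel of some order $m$. Choose $g\in G$ with $\xi(g)=1$.
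Let $N'$ be the $m$-fold cover corresponding to $\gamma^{-1}\langle g\rangle$. Let
$\Delta(z)$ be the order of $H_1(N';\Z[z^{\pm1}])$, with coefficients given by
$\phi$.

\begin{prop}\label{cyclic}
If $\Delta=0$, then $\tau^{(2)}(N,\phi,\gamma)$ vanishes identically. Otherwise it
is multiplicatively convex if and only if $\Delta$ has at least $1+b_3(N)$ zeros on
the unit circle, counted with multiplicity.
\end{prop}

\begin{proof}
Restriction to $\langle g\rangle$ raises determinants to the $m$-th power, and
determinants over $\Z$ are Mahler measures \cite[\S2]{DFL}. The complex of $N'$ is
acyclic over $\mathbb Q(z)$ exactly when $\Delta\ne0$. In that case its Reidemeister
torsion is $\Delta(z)/(z-1)^{1+b_3(N)}$, up to a unit \cite{Tu}. By Jensen's
formula, $m\,U(s\xi)$ equals, up to an affine function of $s$,
\[
\sum_{\alpha}\max\{s,\log|\alpha|\}-(1+b_3(N))\max\{s,0\},
\]
where $\alpha$ runs over the zeros of $\Delta$ in $\C^\times$. This function is
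convex exactly under the stated condition.
\end{proof}

For the figure-eight knot with $G=\Z$, the polynomial $\Delta=z^2-3z+1$ has no zeros
on the unit circle. So the hypothesis on $G$ in Theorems~\ref{main}
and~\ref{convex} cannot be removed.

\subsection{Convexity in the ordinary sense}

Let $N$ be hyperbolic, let $\phi$ be a primitive fibered class, and let $\gamma$ be
the identity. By \cite[Theorem 1.3]{DFL}, the $L^2$-Alexander torsion has a
representative $\tau$ with $\tau(t)=1$ for small $t$ and $\tau(t)=t^{x_N(\phi)}$ for
large $t$. This is the function considered in \cite[\S1.3]{DFL}.

\begin{prop}\label{ordinary}
The function $\tau$ is nondecreasing and multiplicatively convex, and $t\,\tau(t)$
is convex. If the fibre is a once-punctured torus and $\Vol(N)>6\pi\log2$, then
$\tau$ is not convex.
\end{prop}

\begin{proof}
By Theorem~\ref{convex}, $f(s)=\log\tau(e^s)$ is convex. It vanishes near $-\infty$,
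so it is nondecreasing. The right derivative of $t\,\tau(t)$ at $t=e^s$ is
$(1+f'_+(s))e^{f(s)}$, which is nondecreasing. This proves the first statement.

For a once-punctured torus fibre, $x_N(\phi)=1$, so $\tau(t)=t$ for large $t$. If
$\tau$ were convex, all its slopes would be at most $1$. Since $\tau=1$ near $0$,
this would give $\tau(1)\le2$. But $\tau(1)=e^{\Vol(N)/6\pi}>2$.
\end{proof}

An example is the seven-fold cyclic cover of the figure-eight knot complement. Its
volume is greater than $14$, while $6\pi\log2<13.1$.

\end{document}
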